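\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\RS}{\mathrm{RS}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\lc}{lc}
\DeclareMathOperator{\vol}{vol}
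\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\jet}{jet}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\spn}{span}

\title{Explicit Reed-Solomon Codes over Linear-Size Fields\\ are Locally Equivalent to Random Linear Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Reed-Solomon (RS) codes with $n$ random evaluation points in a field of size $O(n)$ behave like random linear codes (RLCs) with respect to list-decodability, list-recoverability and other local coordinate-wise linear (LCL) properties. We remove the randomness without enlarging the field.

Fix a locality, a bound on the number of distinct constraints in a profile, and a slack $\eps>0$. For a suitable constant $C$ and \emph{every} field $\F_q$ with $Cn\le q\le 2^{n/C}$, we find deterministically, in time $q^{O(1)}$, a set of $n$ evaluation points whose RS codes match the RLC threshold of every such property to within $\eps$. This gives explicit RS codes that approach the generalized Singleton bound over fields of linear size, including prime fields and fields of characteristic two. The best previous construction, due to Alrabiah, Goyal and Guruswami (2026), uses extension fields of size $n^{O_\eps(1)}$.

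The evaluation set can also be taken to be a union of constantly many cosets of a multiplicative or additive subgroup, and the codes have mutual correlated agreement up to capacity with error $O(n/q)$. All of these results come from one criterion on the evaluation set. The criterion can be tested in polynomial time, so it also certifies the list-decodability of almost every RS code. Its proof combines hidden-derivative interpolation with the exterior-power argument from Schmidt's subspace theorem.
\end{abstract}

\setcounter{tocdepth}{2}
{\small\tableofcontents}

\section{Introduction}

A \emph{linear code} of length $n$ is a subspace $\cC\subseteq\F_q^n$, and its \emph{rate} is $R=\frac{\dim \cC}n$. This paper compares two kinds of linear codes.
\begin{enumerate}
\item A \emph{random linear code} (RLC) of rate $R$ is the solution space of $(1-R)n$ independent, uniformly random homogeneous linear equations.
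\item The \emph{Reed-Solomon} (RS) code of dimension $k$ on an \emph{evaluation set} $S\subseteq \F_q$ of size $n$ is
\[
\RS(S,k)=\{(f(\alpha))_{\alpha\in S}\mid f\in\F_q[X],\ \deg f<k\}.
\]
\end{enumerate}

A code is \emph{$(\rho,L)$-list-decodable} if no word is within Hamming distance $\rho n$ of $L+1$ distinct codewords. It is \emph{average-radius} list-decodable if this remains true when the $L+1$ distances are averaged. It is \emph{$(\rho,\ell,L)$-list-recoverable} if, whenever $\ell$ symbols are allowed at each coordinate, at most $L$ codewords use an allowed symbol in all but $\rho n$ coordinates. The \emph{generalized Singleton bound} \cite{ST23} limits the list-decoding radius to $\rho\le\frac L{L+1}(1-R)+o(1)$.

Levi, Mosheiff and Shagrithaya \cite{LMS25} placed these notions in the class of \emph{local coordinate-wise linear} (LCL) properties. They proved that each such property has a threshold rate for RLCs, and that an RS code on a \emph{random} evaluation set has the same threshold. For list-decodability and list-recoverability, a field of size $O(n)$ suffices. Their theorem neither exhibits a good evaluation set nor offers a way to recognize one, and they name explicit constructions as a major open problem.

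\subsection{Our Contributions}

We derandomize the equivalence theorem of \cite{LMS25} while keeping the field size linear. Our results apply to every LCL property whose profiles each use a bounded number of distinct subspaces. This covers list-decodability and list-recoverability, and some restriction of this kind is unavoidable (Remark~\ref{rem:types}). Call an evaluation set \emph{faithful} if its RS codes, at all rates, match the RLC thresholds of all these properties up to a fixed slack. We prove the following.

\begin{itemize}
\item \textbf{Explicit codes over every field of linear size.} A deterministic algorithm finds a faithful set of size $n$ in any field $\F_q$ with $Cn\le q\le 2^{n/C}$, in time $q^{O(1)}$ (Theorem~\ref{thm:every}).
\item \textbf{Certification.} A deterministic test with the same running time accepts only faithful sets, and accepts all but an exponentially small fraction of all sets (Theorem~\ref{thm:every}).
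\item \textbf{Structured evaluation sets.} Every multiplicative or additive subgroup of large enough constant index has constantly many cosets whose union is faithful (Theorem~\ref{thm:cosets}). For instance, there are a constant $d$ and a set $J\subseteq\Z/d\Z$ such that
\[
\{\omega^a\mid a\bmod d\in J\}\subseteq\F_p
\]
is faithful for every large prime $p\equiv1\pmod d$ and every generator $\omega$ of $\F_p^\times$.
\end{itemize}

In particular, we obtain explicit RS codes over fields of size $O_\eps(n)$ that are $(1-R-\eps,O(1/\eps))$-list-decodable. Over prime fields, the decoder of \cite{BCPZZ26} applies to them. The resulting codes simultaneously have an explicit description, a linear-size alphabet, a list size of optimal order, and polynomial-time decoding up to capacity.

\subsection{Balanced Sets and the Method of Proof}

An LCL profile assigns a subspace $V_\alpha\subseteq\F_q^b$ to each $\alpha\in S$. The vectors of polynomials $P$ with $P(\alpha)\in V_\alpha$ for all $\alpha$ form an $\F_q[X]$-module. List a reduced basis of this module in order of degree. Roughly speaking, the code behaves like an RLC if, at every large jump in the degrees, the vectors before the jump span a subspace that does not depend on $X$.

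The obstacle to derandomization is that there are exponentially many profiles. Consider instead the modules defined by \emph{the same} condition at every point, where the condition may involve a bounded number of derivatives. There are only $q^{O(1)}$ of these. We call a set \emph{balanced} if all of them behave as described above. Our main technical result is that balanced sets are faithful. The proof has four steps.
\begin{enumerate}
\item In an exterior power, a jump in the degrees becomes a \emph{hyperplane} of vectors whose degrees are too small for the conditions that they satisfy.
\item We interpolate differential equations that hold on this hyperplane. At each point of $S$ we impose the requirements of \emph{all} the subspaces in the profile at once. The interpolation problem is then the same at every point.
\item Balancedness shows that the equations can be taken to have constant coefficients, and to be invariant under every change of parameter.
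\item Reparametrizations of a hyperplane with nonzero derivative fill up the space of jets, so such a hyperplane satisfies no equation of this kind. Hyperplanes with zero derivative are handled by taking $p$-th roots.
\end{enumerate}
Differentiating with respect to a polynomial $h(X)$, rather than $X$, gives more: $h^{-1}(T)$ is faithful whenever $T$ is balanced. Here $T$ may have constant size, which leads to unions of cosets.

\subsection{Background}

\subsubsection{Random RS Codes and Explicit Variants}
Brakensiek, Gopi and Makam \cite{BGM23} showed that generic RS codes attain the generalized Singleton bound. Guo and Zhang \cite{GZ23} approached the bound with random evaluation points in fields of quadratic size, and Alrabiah, Guruswami and Li \cite{AGL24} did so in fields of linear size. The extension to LCL properties is due to \cite{LMS25}. Explicit codes that match RLCs are known among folded codes \cite{CZ25,BCDZ25a} and expander-based codes \cite{JS25}. These are not RS codes, and are linear only over a subfield of their alphabet.

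\subsubsection{Explicit RS Codes}
Early deterministic constructions \cite{ST23,Rot22} need doubly exponential fields at constant rate. Chatterjee, Ghosh, Guo, Gurjar, Raj and Zhang \cite{CGGGRZ26} pass the Johnson bound in quasipolynomial time. The closest result to ours is that of Alrabiah, Goyal and Guruswami \cite{AGG26a}. They construct $(1-R-\eps,O((1-R)/\eps))$-list-decodable RS codes, with deterministic decoders, over extension fields of size $n^{O_\eps(1)}$. To our knowledge, no polynomial-time construction with constant list size up to capacity was known over fields of linear size, or over prime fields.

Brakensiek, Chen, Putterman, Zhang and Zheng \cite{BCPZZ26} showed that in large characteristic \emph{every} RS code can be list-decoded up to capacity, with lists of polynomial size. Jeronimo \cite{Jer26} extended their method to proximity gaps, and \cite{HKS26} gives an exposition of both works. Constant lists, however, require a choice of evaluation set. Full-length codes can have lists of polynomial size over prime fields \cite{AGG26b}, and of superpolynomial size in small characteristic \cite{AGG26b,Zhu26}.

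\subsubsection{Origins of the Techniques}
Interpolation with hidden derivatives, over a weighted simplex of monomials, is due to \cite{BCPZZ26}. We prove a vector-valued version that works in every characteristic. Our estimate for a random monomial follows Demailly's treatment of jet differentials \cite{Dem11}. The passage to a hyperplane in an exterior power is borrowed, together with Davenport's lemma, from the proof of Schmidt's subspace theorem \cite{Sch80}. The principle that a subspace lying below a large jump cannot move is familiar from the Grauert--M\"ulich theorem \cite{GM75}. Following a potential function as the evaluation points are revealed, and passing to quotient profiles, are ideas from \cite{LMS25}.

\subsection{Open Problems}
Our constants are computable but enormous, and we have not tried to optimize them. Can one reach the field size $n\cdot 2^{O(L/\eps)}$ of \cite{AGL24} explicitly? We also give no efficient decoder in small characteristic. Finally, it would be interesting to know whether simple sets, such as intervals in $\F_p$, are balanced.

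\section{Preliminaries}

\subsection{General Notation}
We write $[n]=\{1,\dots,n\}$. The degree of a vector $P$ of polynomials is the largest degree of an entry, and $\lc(P)$ is its vector of coefficients in that degree. Hasse derivatives are defined by $P(\tau+u)=\sum_iP^{[i]}(\tau)u^i$, and $P'=P^{[1]}$. For a function $f$ on $\{0,\dots,a\}$ we write $\partial^2f(i)=f(i+1)-2f(i)+f(i-1)$. The \emph{lower envelope} of a finite set of points in the plane is the largest convex function whose graph lies on or below all of them.

\subsection{Local Coordinate-Wise Linear Properties}
The notions in this subsection are from \cite{LMS25}. We index coordinates by a set $S$ of size $n$. A \emph{$b$-local profile} is a family $\cV=(V_\alpha)_{\alpha\in S}$ of subspaces of $\F_q^b$. We call the distinct subspaces in the family its \emph{types}. For a subspace $U\subseteq \F_q^b$, a code \emph{contains $(\cV,U)$} if some $n\times b$ matrix has codewords as its columns, has its $\alpha$-th row in $V_\alpha$ for each $\alpha$, and has row span $U$. For subspaces $W$ and $U\neq 0$, put
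\begin{equation}\label{eq:threshold}
\rk_\cV(W)=\sum_{\alpha\in S}\big(\dim W-\dim(W\cap V_\alpha)\big),\qquad
R_{\cV,U}=\max_{W\subsetneq U}\frac{\rk_\cV(U)-\rk_\cV(W)}{n(\dim U-\dim W)}.
\end{equation}

A \emph{$b$-LCL property} $\cP$, where $b\ge2$, is given by a family $\cF$ of profiles. A code satisfies $\cP$ if it contains $(\cV,U)$ for some $\cV\in\cF$ and some $U$ on which the $b$ coordinate functions are distinct. The \emph{threshold} $R_\cP$ is the minimum of $R_{\cV,U}$ over these pairs.

\begin{theorem}[\cite{LMS25}]\label{thm:LMS}
\begin{enumerate}
\item An RLC of rate $R$ satisfies $\cP$ with probability at least $1-q^{-\eps n+b^2}$ if $R\ge R_\cP+\eps$, and with probability at most $|\cF|\,q^{-\eps n+b^2}$ if $R\le R_\cP-\eps$.
\item The complement of $(\rho,\ell,L)$-list-recoverability is $(L+1)$-LCL, and so is the complement of average-radius $(\rho,L)$-list-decodability. In both cases the types are defined by equalities between coordinates, so there are at most $(L+1)^{L+1}$ of them.
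\item The latter property has threshold at least $1-\rho(1+\frac1L)$.
\end{enumerate}
\end{theorem}

\subsection{Reduced Bases and Local Conditions}\label{sec:reduced}
Let $F$ be a field. A basis of a submodule of $F[X]^a$ is \emph{reduced} if its leading coefficient vectors are linearly independent. Reduced bases exist and can be computed in polynomial time \cite{For75,MS03}.

Let $\cE\subseteq F[X]^a$ have rank $a$, and let $e_1,\dots,e_a$ be a reduced basis with degrees $\delta_1\le\dots\le\delta_a$. Then $\deg\sum_l g_le_l=\max_l(\deg g_l+\delta_l)$. Hence $\delta_l$ is the least $\delta$ such that $\cE$ contains $l$ independent vectors of degree at most $\delta$. Put $\sigma(i)=\delta_1+\dots+\delta_i$. For $0<i<a$, the \emph{gap at $i$} is
\[
\delta_{i+1}-\delta_i=\partial^2\sigma(i).
\]
If the gap is positive, we call the $F(X)$-span of $e_1,\dots,e_i$ a \emph{piece} of $\cE$. It is the span of all elements of $\cE$ of degree less than $\delta_{i+1}$. Reduced bases remain reduced when $F$ is extended.

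For a submodule $\cN$ of any rank, let $\vol\cN$ be the degree of the wedge product of a basis. For a reduced basis, this is the sum of the degrees. If $\cN'\subseteq\cN$ have the same rank, then $\vol\cN'=\vol\cN+\dim_F\cN/\cN'$. The \emph{height} of a subspace $\cU\subseteq F(X)^a$ is $\hgt\cU=\vol(\cU\cap F[X]^a)$. We call $\cU$ \emph{constant} if it is the span $W(X)$ of a subspace $W\subseteq F^a$. This is equivalent to $\hgt\cU=0$.

\begin{lemma}\label{lem:vol}
Let $\cU\subseteq F(X)^a$ have dimension $i$, where $0<i<a$. If $\cU$ is the span of $e_1,\dots,e_i$ then $\vol(\cU\cap\cE)=\sigma(i)$. Otherwise, $\vol(\cU\cap\cE)\ge\sigma(i)+\partial^2\sigma(i)$.
\end{lemma}
\begin{proof}
The wedges $e_I$ with $|I|=i$ have independent leading coefficients, and $\deg e_I=\sum_{l\in I}\delta_l$. The wedge of a basis of $\cU\cap\cE$ is a polynomial combination of them. In the first case it is a scalar multiple of $e_{[i]}$. In the second case it involves some $I\ne[i]$.
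\end{proof}

A \emph{local condition} of dimension $a$ and order $g$ is an $F[[\tau]]$-module $\Gamma$ with $\tau^gF[[\tau]]^a\subseteq\Gamma\subseteq F[[\tau]]^a$. A vector $P\in F[X]^a$ \emph{satisfies $\Gamma$ at $\alpha$} if $P(\alpha+\tau)\in\Gamma$. Let $\cost_\alpha(\cN)$ be the $F$-dimension of the image of $\cN$ in $F[[\tau]]^a/\Gamma$ under $P\mapsto P(\alpha+\tau)$. For a subspace $\cU$ we set $\cost_\alpha(\cU)=\cost_\alpha(\cU\cap F[X]^a)$. For a constant subspace $W(X)$ this number does not depend on $\alpha$, and we denote it by $\cost(W)$.

Suppose that $\cE$ consists of the vectors that satisfy a given local condition $\Gamma_\alpha$ at each point $\alpha$ of a finite set $T$. The Chinese remainder theorem gives
\begin{equation}\label{eq:CRT}
\vol(\cN\cap\cE)=\vol\cN+\sum_{\alpha\in T}\cost_\alpha(\cN),\qquad
\vol(\cU\cap\cE)=\hgt\cU+\sum_{\alpha\in T}\cost_\alpha(\cU).
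\end{equation}
In particular, $\sigma(a)=\sum_\alpha\codim\Gamma_\alpha$. When every $\Gamma_\alpha$ equals $\Gamma$, we denote this module by $\cE_T(\Gamma)$ and call its variable $t$.

\section{Organization and Formal Statements of Main Results}

\subsection{Explicit Evaluation Sets}

\begin{definition}
A set $S\subseteq\F_q$ of size $n$ is \emph{$(b,m,\eps)$-faithful} if the following holds for every $k\in[n]$, every $b$-local profile $\cV$ with at most $m$ types, and every nonzero subspace $U\subseteq\F_q^b$.
\begin{enumerate}
\item If $\frac kn\le R_{\cV,U}-\eps$, then $\RS(S,k)$ does not contain $(\cV,U)$.
\item If $\frac kn\ge R_{\cV,U}+\eps$, then $\RS(S,k)$ contains $(\cV,U)$.
\end{enumerate}
\end{definition}

Let $S$ be faithful, and let $\cP$ be a $b$-LCL property each of whose profiles has at most $m$ types. Then $\RS(S,k)$ fails $\cP$ at rates up to $R_\cP-\eps$, and satisfies $\cP$ at rates from $R_\cP+\eps$ on.

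\begin{theorem}[Construction and certification over every field]\label{thm:every}
For all $b,m\in\N$ and $\eps>0$ there is a constant $C$ such that the following holds whenever $Cn\le q\le2^{n/C}$.
\begin{enumerate}
\item A deterministic algorithm finds a $(b,m,\eps)$-faithful set of size $n$ in $\F_q$, in time $q^C$.
\item A deterministic test, running in time $q^C$, accepts only $(b,m,\eps)$-faithful sets. It accepts a uniformly random set of size $n$ with probability at least $1-2^{-n/C}$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Unions of cosets]\label{thm:cosets}
For all $b,m\in\N$ and $\eps>0$, and every large enough $s$, there is a constant $C$ such that the following holds.
\begin{enumerate}
\item Let $H$ be a subgroup of $\F_q^\times$ or of $(\F_q,+)$. Among any $C$ distinct cosets of $H$ there are $s$ whose union is $(b,m,\eps)$-faithful. Given $H$ and coset representatives, they can be found deterministically with $O(|H|)$ field operations.
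\item There are a prime $d$ and a set $J\subseteq\Z/d\Z$ of size $s$ such that $\{\omega^a\mid a\bmod d\in J\}$ is $(b,m,\eps)$-faithful for every large enough prime $p\equiv1\pmod d$ and every generator $\omega$ of $\F_p^\times$.
\end{enumerate}
\end{theorem}

When $H$ has constant index, the field size is again $O(n)$.

\begin{remark}[The bound on the number of types]\label{rem:types}
Let $V_\alpha=\spn\{(1,\alpha)\}$. Then $R_{\cV,\F_q^2}=\frac12$, but the polynomials $1$ and $X$ show that $\RS(S,2)$ contains $(\cV,\F_q^2)$. So no fixed evaluation set can match RLCs on all profiles.
\end{remark}

\subsection{The Criterion}

\begin{definition}
A finite set $T\subseteq F$ is \emph{$D$-balanced} over $F$ if, for every local condition $\Gamma$ over $F$ of dimension at most $D$ and order $D$, every piece of $\cE_T(\Gamma)$ whose gap exceeds $|T|/D$ is constant.
\end{definition}

This property is preserved when $D$ is decreased, and when $F$ is replaced by a subfield that contains $T$. We prove the next theorem in Sections~\ref{sec:faithful} and~\ref{sec:hyperplane}.

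\begin{theorem}[Balanced sets are faithful]\label{thm:criterion}
For all $b,m\in\N$ and $\eps>0$ there is a constant $D$ such that the following holds. Let $T\subseteq\F_q$ be $D$-balanced, with $s=|T|\ge D^2$. Let $h\in\F_q[X]$ have degree $N\ge1$, and suppose that
\[
S=\{\alpha\in\F_q\mid h(\alpha)\in T\}
\]
has $n=sN$ elements. Then $S$ is $(b,m,\eps)$-faithful.
\end{theorem}

In Section~\ref{sec:balanced} we show how to find balanced sets.

\begin{theorem}[Finding balanced sets]\label{thm:balanced}
Fix $D\in\N$.
\begin{enumerate}
\item There is a constant $C$ for which both statements of Theorem~\ref{thm:every} hold with ``$D$-balanced'' in place of ``$(b,m,\eps)$-faithful''.
\item For each $s\ge4D^7$, one can compute a finite set $\Xi$ of nonzero polynomials in $\Z[t_1,\dots,t_s]$ with the following property. For a field $F$, let $\Delta_F$ be the product of those members of $\Xi$ that are nonzero in $F[t_1,\dots,t_s]$. Every tuple in $F^s$ at which $\Delta_F$ does not vanish has distinct entries, and these form a $D$-balanced set.
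\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:every} and~\ref{thm:cosets} given Theorems~\ref{thm:criterion} and~\ref{thm:balanced}]
For Theorem~\ref{thm:every}, take $h=X$. The condition $n\ge D^2$ is automatic once $C$ is large.

For Theorem~\ref{thm:cosets}, let $\Delta$ be the product of all members of $\Xi$, and let $C>\deg\Delta$. Take $h=X^{|H|}$ in the multiplicative case and $h=\prod_{\beta\in H}(X-\beta)$ in the additive case. Then $h$ is a group homomorphism with kernel $H$, so it maps the given cosets onto a set $\Omega$ of size $C$. The nonzero polynomial $\Delta_{\F_q}$ cannot vanish on all of $\Omega^s$. Trying these constantly many tuples proves the first item.

For the second item, fix an integer $e>\max\{1,\deg\Delta\}$ and a prime $d>e^s$, and let $J=\{1,e,\dots,e^{s-1}\}$. The integer polynomial $\Delta(z,z^e,\dots,z^{e^{s-1}})$ is nonzero and has degree less than $d-1$. It is therefore coprime to the $d$-th cyclotomic polynomial, and remains so modulo every large prime $p$. Hence it does not vanish at $\zeta=\omega^{(p-1)/d}$. Apply Theorem~\ref{thm:criterion} to $T=\{\zeta^j\mid j\in J\}$ and $h=X^{(p-1)/d}$.
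\end{proof}

\subsection{List-Decodability, List-Recoverability and Correlated Agreement}

\begin{corollary}\label{cor:apps}
Fix $R,\eps\in(0,1)$ and $L,\ell\in\N$ with $\ell\ge 2$. For a suitable choice of constants in Theorem~\ref{thm:every} or Theorem~\ref{thm:cosets}, the resulting code $\cC=\RS(S,Rn)$ has the following properties.
\begin{enumerate}
\item It is average-radius $\big(\frac L{L+1}(1-R-\eps),L\big)$-list-decodable.
\item For large $n$, it is $\big(1-R-\eps,\ \ell,\ (\frac{\ell}{R+\eps})^{O(1+R/\eps)}\big)$-list-recoverable.
\item For all $u,v\in\F_q^S$, all but at most $n\cdot\eps^{-(1+4/\eps)}$ values $z\in\F_q$ satisfy the following. If $u+zv$ agrees with a codeword on a set $A$ of size at least $(R+\eps)n$, then $u$ and $v$ each agree with a codeword on $A$.
\end{enumerate}
\end{corollary}

The first item is immediate from Theorem~\ref{thm:LMS}. For the second, we use \cite[Theorem 1.3]{BCDZ25b}: over all large enough fields, an RLC of rate $R+\frac\eps2$ is, with high probability, list-recoverable with the stated parameters. By Theorem~\ref{thm:LMS}, the threshold of the complementary property is then at least $R+\frac\eps4$ for large $n$, and faithfulness applies.

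The third item is \emph{mutual correlated agreement}, and we prove it in Appendix~\ref{app:mca}. A bound linear in $n$ was known for random evaluation sets \cite{GG25}. For prescribed evaluation sets, \cite{Jer26} gives $n^{O(1)}$ in large characteristic.

\section{Finding Balanced Sets---Proof of Theorem~\ref{thm:balanced}}\label{sec:balanced}

Fix a local condition $\Gamma$ over $F$ of dimension $a\le D$ and order $D$. Let $\kappa$ be the lower envelope of the points $(\dim W,\cost W)$, where $W$ ranges over the subspaces of $F^a$. Note that $0\le\kappa\le D^2$. We call $\alpha\in F\setminus T$ \emph{bad for $(T,\Gamma)$} if some piece $\cU$ of $\cE_T(\Gamma)$ has $\cost_\alpha(\cU)<\kappa(\dim\cU)$.

\begin{lemma}[Few points are bad]\label{lem:fewbad}
Let $F_0\subseteq F$ be a subfield that contains $T$ and over which $\Gamma$ is defined. The bad points for $(T,\Gamma)$ are roots of a nonzero polynomial over $F_0$ of degree at most $D^4|T|$.
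\end{lemma}
\begin{proof}
Let $\cU$ be a piece. Let $u_1,\dots,u_i$ be a reduced basis of $\cU\cap F[t]^a$ defined over $F_0$, and let $W$ be the span of the $\lc(u_l)$. Consider the vectors
\[
\tau^cu_l(z+\tau)\bmod\Gamma\qquad(0\le c<D,\ l\in[i]).
\]
At $z=\alpha$ their rank is $\cost_\alpha(\cU)$. Each of them is a polynomial in $z$ of degree at most $\deg u_l$, and its coefficient in that degree is $\tau^c\lc(u_l)\bmod\Gamma$. These coefficient vectors have rank $\cost W\ge\kappa(i)$.

Choose a nonzero minor of size $\cost W$ among the coefficient vectors. The corresponding minor of the original vectors is a nonzero polynomial in $z$. Its degree is at most $D\hgt\cU\le D\sigma(a)\le D^3|T|$, and $\cost_\alpha(\cU)\ge\kappa(i)$ away from its roots. Multiply these polynomials over the at most $D$ pieces.
\end{proof}

For distinct points $t_1,\dots,t_s$, write $T_j=\{t_1,\dots,t_j\}$. We say that step $j$ is \emph{bad for $\Gamma$} if $t_j$ is bad for $(T_{j-1},\Gamma)$.

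\begin{lemma}[Few bad steps imply balance]\label{lem:steps}
Let $s\ge D^4$. If every $\Gamma$ has at most $\frac s{4D^3}$ bad steps, then $T_s$ is $D$-balanced.
\end{lemma}
\begin{proof}
Fix $\Gamma$, and let $\cE_j=\cE_{T_j}(\Gamma)$, with degrees $\delta_l^{(j)}$ and partial sums $\sigma_j$. Since $(t-t_j)^D\cE_{j-1}\subseteq\cE_j\subseteq\cE_{j-1}$, we have
\begin{equation}\label{eq:sandwich}
\delta_l^{(j-1)}\le\delta_l^{(j)}\le\delta_l^{(j-1)}+D.
\end{equation}
Define the potential
\[
\phi_j=\max_{0\le i\le a}\big(j\kappa(i)-\sigma_j(i)-D\,i(a-i)\big).
\]
The expression in parentheses vanishes at $i=0$ and at $i=a$, so $\phi_j\ge0$. Also $\phi_0=0$, and $\phi_j\le\phi_{j-1}+D^2$ for every $j$.

We claim that $\phi_j\le\phi_{j-1}$ if step $j$ is not bad. We may assume that $\phi_j>0$, so the maximum is attained at some $0<i<a$. The second difference at a maximum is nonpositive, and $\kappa$ is convex. Hence $\partial^2\sigma_j(i)\ge2D$.

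By \eqref{eq:sandwich}, $\cE_{j-1}$ also has a positive gap at $i$. Its first $i$ basis vectors, multiplied by $(t-t_j)^D$, lie in $\cE_j$ and have degree less than $\delta^{(j)}_{i+1}$. So $\cE_{j-1}$ and $\cE_j$ have the same piece $\cU$ of dimension $i$. By \eqref{eq:CRT},
\[
\sigma_j(i)=\sigma_{j-1}(i)+\cost_{t_j}(\cU)\ge\sigma_{j-1}(i)+\kappa(i),
\]
which proves the claim.

It follows that $s\kappa-\sigma_s\le\frac{D^3}4+\frac s{4D}\le\frac s{2D}$. On the other hand, $\sigma_s$ is convex and $\sigma_s(\dim W)\le s\cost W$ for every $W$, by Lemma~\ref{lem:vol} and \eqref{eq:CRT}. Thus
\[
s\kappa-\tfrac s{2D}\le\sigma_s\le s\kappa .
\]
Now suppose that $\partial^2\sigma_s(i)>s/D$. Then $\partial^2\kappa(i)>0$, so $i$ is a corner of the envelope, and some $W$ of dimension $i$ has $\cost W=\kappa(i)$. Therefore
\[
\vol(W(t)\cap\cE_s)=s\kappa(i)<\sigma_s(i)+\partial^2\sigma_s(i).
\]
By Lemma~\ref{lem:vol}, the piece of dimension $i$ is $W(t)$.
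\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:balanced}]
Each $\Gamma$ is determined by a subspace of $F^{aD}$, and hence by at most $D^4$ field elements.

\emph{First item.} There are at most $Dq^{D^4}$ conditions $\Gamma$. The test computes a reduced basis of each $\cE_T(\Gamma)$ and checks the definition.

For the construction, let $\beta_j(\Gamma)$ be the number of bad steps among the first $j$, and let $\Psi_j=\sum_\Gamma2^{\beta_j(\Gamma)}$. Choose $t_j$ uniformly from $\F_q\setminus T_{j-1}$. By Lemma~\ref{lem:fewbad}, the step is bad for a given $\Gamma$ with probability at most $\pi=\frac{D^4n}{q-n}$. So the conditional expectation of $\Psi_j$ is at most $(1+\pi)\Psi_{j-1}$. For $C$ large enough we have $n\ge D^4$ and
\[
\mathbb E\,\Psi_n\le Dq^{D^4}(1+\pi)^n\le2^{n/(8D^3)}.
\]
By Markov's inequality and Lemma~\ref{lem:steps}, a random set is balanced with probability at least $1-2^{-n/(8D^3)}$. The algorithm instead chooses each $t_j$ so as to minimize $\Psi_j$, which takes time $q^{O_D(1)}$. It ends with $\Psi_n\le2^{n/(8D^3)}$, so its output is balanced.

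\emph{Second item.} First let $K$ be algebraically closed, and let $t_1,\dots,t_s\in K$ be algebraically independent over the prime field. Any $\Gamma$ over $K$ is defined over a subfield $F_0$ of transcendence degree at most $D^4$. Hence at most $D^4$ indices $j$ have $t_j$ algebraic over $F_0(t_1,\dots,t_{j-1})$. By Lemma~\ref{lem:fewbad}, only these steps can be bad. Since $D^4\le\frac s{4D^3}$, the set is balanced over $K$.

Next, the statement ``$t_1,\dots,t_s$ are distinct and form a $D$-balanced set'' is a first-order formula in the language of rings, depending only on $D$ and $s$. Indeed, $\Gamma$ is described by boundedly many field elements. So is a reduced basis of $\cE_T(\Gamma)$, whose degrees are at most $Ds$. Such a basis is characterized by satisfying $\Gamma$ on $T$, having independent leading coefficients, and having degrees that sum to $s\codim\Gamma$.

The theory of algebraically closed fields has effective quantifier elimination, uniformly in the characteristic \cite[Section 3.2]{Mar02}. Our formula is thus equivalent to a Boolean combination of integer polynomial equations. Let $\Xi$ consist of the nonzero polynomials that appear in it. A tuple at which $\Delta_F$ does not vanish satisfies exactly the same equations from $\Xi$ as an algebraically independent tuple in the same characteristic. It is therefore balanced over $\overline F$, and so over $F$.
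\end{proof}

\section{Balanced Sets are Faithful---Proof of Theorem~\ref{thm:criterion}}\label{sec:faithful}

From now on $F=\F_q$ has characteristic $p$, and we may assume that $\eps<1$. A \emph{diagonal condition} is a pair $(A,c)$ with $A\in \mathrm{GL}_B(F)$ and $c\in\{0,\dots,b\}^B$. It stands for the local condition
\[
\Lambda_{A,c}=A\cdot\diag(\tau^{c_1},\dots,\tau^{c_B})\cdot F[[\tau]]^B .
\]
We write $|c|=\sum_jc_j$. A vector $P$ satisfies this condition at $\alpha$ if the $j$-th entry of $A^{-1}P$ vanishes there to order at least $c_j$, for every $j$. This does not depend on the choice of local parameter. The following proposition is the heart of the proof.

\begin{proposition}[Overdetermined hyperplanes are stationary]\label{prop:hyperplane}
For all $B\ge2$, $b,m\in\N$ and $\gamma\in(0,1)$ there is a constant $D$ such that the following holds for $T,h,S$ as in Theorem~\ref{thm:criterion}.

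Let $(A_\alpha,c_\alpha)_{\alpha\in S}$ be diagonal conditions that take at most $m$ distinct values. Let $f_1,\dots,f_{B-1}\in F[X]^B$ be linearly independent over $F(X)$, and suppose that each of them satisfies $(A_\alpha,c_\alpha)$ at every $\alpha\in S$. Suppose that their $j$-th entries have degree at most $k_j$, where $k_j\ge0$ and
\[
\sum_{j=1}^Bk_j\le\sum_{\alpha\in S}|c_\alpha|-\gamma n .
\]
Then every $\lambda\in F[X]^B$ orthogonal to $f_1,\dots,f_{B-1}$ satisfies $\lambda\wedge\lambda'=0$.
\end{proposition}

We prove it in Section~\ref{sec:hyperplane}, and deduce Theorem~\ref{thm:criterion} from it here. Set $\gamma=\eps/b^2$. Take $D$ large enough for the proposition to hold for all $2\le B\le2^b$, and so that $\eps D^2\ge2b$.

For an $a$-local profile $\cV$ with $a\le b$, let
\[
\cE_\cV=\{P\in F[X]^a\mid P(\alpha)\in V_\alpha\text{ for all }\alpha\in S\},
\]
and let $\sigma_\cV$ denote the partial sums of its degrees. For $\cU\subseteq F(X)^a$, let $\cU(\alpha)$ be the space of values at $\alpha$ of $\cU\cap F[X]^a$. It has the same dimension as $\cU$, and \eqref{eq:CRT} becomes
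\begin{equation}\label{eq:profilevol}
\vol(\cU\cap\cE_\cV)=\hgt\cU+\sum_{\alpha\in S}\big(\dim\cU-\dim(\cU(\alpha)\cap V_\alpha)\big).
\end{equation}

\subsection{From a Gap to a Hyperplane}
We need a polynomial form of Davenport's lemma.

\begin{lemma}\label{lem:davenport}
Let $f_1,\dots,f_{B-1}\in F[X]^B$ have independent leading coefficients and degrees $d_1\le\dots\le d_{B-1}$. The module that they generate has a basis whose $j$-th entries have degree at most $k_j$, where $(k_1,\dots,k_B)$ is a permutation of $(d_1,\dots,d_{B-1},d_{B-1})$.
\end{lemma}
\begin{proof}
By Gaussian elimination, we may permute the coordinates so that, for every $l$, the vectors $\lc(f_1),\dots,\lc(f_l)$ are independent on the first $l$ coordinates.

Fix $l$, and consider the vectors $P=\sum_{i<l}g_if_i$ with $\deg g_i\le d_l-d_i$. Map such a $P$ to the coefficients of $X^{d_i},\dots,X^{d_l}$ in its $i$-th entry, for all $i<l$. The source and the target of this linear map have the same dimension. The map is also injective. Indeed, if $P\ne0$ has degree $d$, then $\lc(P)$ is a nontrivial combination of those $\lc(f_i)$ with $i<l$ and $d_i\le d$. These indices form an initial segment, so $\lc(P)$ is nonzero in a coordinate $i<l$ with $d_i\le d\le d_l$.

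We can therefore subtract such a $P$ from $f_l$, so that the $i$-th entry has degree less than $d_i$ for every $i<l$, while the degree stays at most $d_l$. Doing this for all $l$ is a unitriangular change of basis, and the new basis has the required form.
\end{proof}

\begin{lemma}[Pieces below a large gap are stationary]\label{lem:stationary}
Let $\cV$ be an $a$-local profile with $a\le b$ and at most $m$ types. Suppose that the gap of $\cE_\cV$ at $i$ is at least $\gamma n$, and let $e_1,\dots,e_a$ be a reduced basis. Then the Pl\"ucker vector $\lambda$ of $e_1,\dots,e_i$ satisfies $\lambda\wedge\lambda'=0$.
\end{lemma}
\begin{proof}
We work in the exterior power of order $a-i$, which has dimension $B=\binom ai$. For each type $V$, fix a basis $v_1,\dots,v_a$ of $F^a$ that extends a basis of $V$. Let $A$ have the wedges $v_J$ with $|J|=a-i$ as its columns, and let $c_J$ be the number of $j\in J$ with $v_j\notin V$. Every wedge $e_I$ with $|I|=a-i$ satisfies $(A,c)$ at each point of type $V$. Moreover,
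\[
\sum_{\alpha\in S}|c_\alpha|=\binom{a-1}{a-i-1}\sum_{\alpha\in S}\codim V_\alpha=\binom{a-1}{a-i-1}\sum_{l=1}^a\delta_l=\sum_I\deg e_I .
\]

Let $I_0=\{i+1,\dots,a\}$. Every other $e_I$ has degree at most $\deg e_{I_0}-\gamma n$. Apply Lemma~\ref{lem:davenport} to these $B-1$ vectors. We obtain a basis $f_1,\dots,f_{B-1}$ of the module that they generate, with $\sum_jk_j\le\sum_I\deg e_I-\gamma n$. The $f_l$ are annihilated by the functional $x\mapsto x\wedge e_1\wedge\dots\wedge e_i$, whose coefficients are the entries of $\lambda$ up to order and sign. Proposition~\ref{prop:hyperplane} now applies.
\end{proof}

\subsection{Constant Subspaces Determine the Degrees}
Let $\kappa_\cV$ be the lower envelope of the points $(\dim W,\rk_\cV W)$, for $W\subseteq F^a$.

\begin{lemma}\label{lem:polygon}
Every $a$-local profile $\cV$ with $a\le b$ and at most $m$ types satisfies $\sigma_\cV\ge\kappa_\cV-\frac{\eps n}2$.
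\end{lemma}
\begin{proof}
Fix $a$. Among the finitely many such profiles $\cV$ and indices $0\le i\le a$, choose a pair that maximizes
\[
\phi(\cV,i)=\kappa_\cV(i)-\sigma_\cV(i)-\gamma n\cdot i(a-i).
\]
It suffices to show that the maximum is not positive, so suppose that it is. Since $\phi$ vanishes for $i\in\{0,a\}$, we have $0<i<a$. Taking second differences shows that the gap at $i$ is at least $2\gamma n$. Let $\cU$ be the corresponding piece. It is not constant, since otherwise \eqref{eq:profilevol} would give $\sigma_\cV(i)\ge\kappa_\cV(i)$.

By Lemma~\ref{lem:stationary}, all ratios of Pl\"ucker coordinates of $\cU$ have derivative zero. As $F$ is perfect, they are $p$-th powers in $F(X)$. Up to sign, the entries of the reduced row echelon basis of $\cU$ are such ratios. Let $\widetilde\cU$ be the span of the entrywise $p$-th roots of this basis.

A basis of $\widetilde\cU\cap F[X]^a$ has a wedge with coprime entries. Raising the basis entrywise to the $p$-th power preserves this property, and so gives a basis of $\cU\cap F[X]^a$. Hence $\hgt\cU=p\cdot\hgt\widetilde\cU$, and $\cU(\alpha)$ is the image of $\widetilde\cU(\alpha)$ under the coordinate-wise Frobenius automorphism.

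Let $\widetilde V_\alpha$ be the preimage of $V_\alpha$ under that automorphism. The profile $\widetilde\cV$ has at most $m$ types, and $\kappa_{\widetilde\cV}=\kappa_\cV$. By Lemma~\ref{lem:vol} and \eqref{eq:profilevol},
\[
\sigma_{\widetilde\cV}(i)\le\vol(\widetilde\cU\cap\cE_{\widetilde\cV})=\sigma_\cV(i)-\big(1-\tfrac1p\big)\hgt\cU<\sigma_\cV(i).
\]
This contradicts the choice of $(\cV,i)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion} given Proposition~\ref{prop:hyperplane}]
Fix $k$, $\cV$ and $U\ne0$. Since $k\le n$, matrices of codewords correspond to vectors $P$ of degree less than $k$. The row span of the matrix is the smallest subspace that contains all the coefficient vectors of $P$.

Suppose first that the code contains $(\cV,U)$, as witnessed by $P$. Let $W\subsetneq U$ attain the maximum in \eqref{eq:threshold}, and consider the profile $\overline\cV$ on $U/W$ given by
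\[
\overline V_\alpha=((V_\alpha\cap U)+W)/W.
\]
For $W\subseteq W'\subseteq U$, the modular law and the choice of $W$ give
\[
\rk_{\overline\cV}(W'/W)=\rk_\cV(W')-\rk_\cV(W)\ge nR_{\cV,U}\cdot\dim(W'/W).
\]
Hence $\kappa_{\overline\cV}(1)\ge nR_{\cV,U}$. The image of $P$ is a nonzero element of $\cE_{\overline\cV}$. By Lemma~\ref{lem:polygon}, $k>\sigma_{\overline\cV}(1)\ge nR_{\cV,U}-\frac{\eps n}2$. This proves the first requirement of faithfulness.

Suppose next that $k\ge(R_{\cV,U}+\eps)n$. Replacing each $V_\alpha$ by $V_\alpha\cap U$, we may identify $U$ with $F^a$. By \eqref{eq:threshold}, $\kappa_\cV(a-1)\ge\rk_\cV(U)-nR_{\cV,U}$. Also $\sigma_\cV(a)=\rk_\cV(U)$. Lemma~\ref{lem:polygon} therefore gives
\[
\delta_a=\sigma_\cV(a)-\sigma_\cV(a-1)\le nR_{\cV,U}+\tfrac{\eps n}2\le k-b.
\]
Let $P=\sum_lg_le_l$, where the $g_l$ are uniformly random polynomials of degree less than $b$. Then $P\in\cE_\cV$ and $\deg P<k$. A fixed nonzero functional on $F^a$ is nonzero on some $e_l$, so it annihilates $P$ with probability at most $q^{-b}$. There are fewer than $q^b$ such functionals. Thus some choice of $P$ has row span $U$.
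\end{proof}

\section{Overdetermined Hyperplanes are Stationary---Proof of Proposition~\ref{prop:hyperplane}}\label{sec:hyperplane}

Throughout this section, $\eta=\frac\gamma{10bmB}$ and $K$ is the algebraic closure of $F$.

\subsection{A Space of Differential Forms}
We use variables $Y_{i,j}$ for $0\le i<r$ and $j\in[B]$, where $Y_{i,j}$ stands for the $i$-th Hasse derivative of the $j$-th entry of a vector. Give $Y_{i,j}$ the weight $i+1$. For a monomial $\mu$, let $\deg_j\mu$ be its total degree in $Y_{0,j},\dots,Y_{r-1,j}$. Given integers $w$ and $M$, define the \emph{deviation} of a monomial of weight at most $w$ by
\[
\dev\mu=(w-\wt\mu)+\sum_{j=1}^B|\deg_j\mu-M| .
\]

\begin{lemma}\label{lem:simplex}
There are integers $r\ge2$, $w$ and $M\ge1/\eta$, depending only on $B$ and $\eta$, such that the average deviation of the monomials of weight at most $w$ is at most $\eta M$.
\end{lemma}
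\begin{proof}
Fix $r$, and let $v=rB+1$ and $H_r=\sum_{i=1}^r\frac1i$. For a uniformly random monomial $\mu$ of weight at most $w$, with exponents $y_{i,j}$, put
\[
x_{i,j}=\frac{(i+1)y_{i,j}}w,\qquad x_*=1-\frac{\wt\mu}w .
\]
As $w\to\infty$, the vector $x$ converges in distribution to a uniform point of the simplex with $v$ coordinates. The coordinates of this point have mean $1/v$ and variance at most $1/v^2$, and they are negatively correlated. So in the limit,
\[
\frac{\deg_j\mu}w=\sum_i\frac{x_{i,j}}{i+1}
\]
has mean $H_r/v$ and variance at most $2/v^2$. With $M=\lfloor wH_r/v\rfloor$ we obtain
\[
\limsup_{w\to\infty}\frac{\mathbb E\dev\mu}M\le\frac{1+\sqrt2B}{H_r}.
\]
Choose $r$ so that the right-hand side is less than $\eta$, and then take $w$ large.
\end{proof}

Let $\cQ^+$ be the $F$-span of the monomials of weight at most $w$. Let $\cQ\subseteq\cQ^+$ be the span of those that also satisfy $\sum_j|\deg_j\mu-M|\le2\eta M$, and put $a=\dim\cQ$. By Markov's inequality, $a\ge\frac12\dim\cQ^+$. We now fix $D$ so that
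\begin{equation}\label{eq:D}
D\ge a^2wr,\qquad D\ge MbB,\qquad D^2>\frac{4MBr+4w}{\gamma M}.
\end{equation}

\subsection{One Local Condition Serves All Types}
For a polynomial $Q$ in the variables $Y$ with coefficients in $F[[\tau]]$, and for $P\in F[[\tau]]^B$, let $Q\{P\}$ be the power series obtained by setting $Y_{i,j}=P_j^{[i]}(\tau)$. We use the same notation over $K$.

For a diagonal condition $(A,c)$, let $\Phi_{A,c}$ be the substitution that first replaces each vector $(Y_{i,1},\dots,Y_{i,B})$ by its image under $A$, and then maps
\begin{equation}\label{eq:subst}
Y_{i,j}\mapsto\sum_{l\le\min\{i,c_j\}}\binom{c_j}l\tau^{c_j-l}\,Y_{i-l,j}.
\end{equation}
By the Leibniz rule, $(\Phi_{A,c}Q)\{P\}=Q\{A\diag(\tau^{c_1},\dots,\tau^{c_B})P\}$. Define
\[
\Gamma=\big\{Q\in\cQ[[\tau]]\ \big|\ \Phi_{A_\alpha,c_\alpha}Q\equiv0\bmod\tau^{M|c_\alpha|}\text{ for all }\alpha\in S\big\}.
\]
This is a local condition of dimension $a\le D$ and order $MbB\le D$.

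A nonzero polynomial in $Y$ takes a nonzero value over $K$. Hence, after extending scalars to $K$,
\begin{equation}\label{eq:semantic}
Q\in\Gamma\iff Q\{P\}\equiv0\bmod\tau^{M|c_\alpha|}\ \text{ for all }\alpha\in S\text{ and all }P\in\Lambda_{A_\alpha,c_\alpha}.
\end{equation}

\begin{lemma}\label{lem:codim}
The codimension of $\Gamma$ is at most $2bm\eta Ma$.
\end{lemma}
\begin{proof}
Fix one of the at most $m$ pairs $(A,c)$. The first substitution in $\Phi_{A,c}$ preserves $\cQ^+$. The substitution \eqref{eq:subst} preserves each $\deg_j$, and loses one power of $\tau$ for each unit of weight that it removes. Hence every monomial $\mu$ that occurs in $\Phi_{A,c}Q$, for $Q\in\cQ[[\tau]]$, has weight at most $w$. Moreover, its coefficient has $\tau$-adic order at least
\[
\sum_jc_j\deg_j\mu-(w-\wt\mu)\ \ge\ M|c|-b\cdot\dev\mu .
\]
Making this coefficient vanish modulo $\tau^{M|c|}$ takes at most $b\cdot\dev\mu$ linear constraints. By Lemma~\ref{lem:simplex}, the total over all $\mu$ is at most $b\eta M\dim\cQ^+\le2b\eta Ma$.
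\end{proof}

Let $\cE=\cE_T(\Gamma)\subseteq\cQ[t]$, with reduced basis $e_1,\dots,e_a$. By Lemma~\ref{lem:codim}, $\delta_1\le\sigma(a)/a\le2bm\eta Ms$. Let $\nu$ be the first index at which the gap exceeds $s/D$, or $\nu=a$ if there is none. Since $a\le D$ and $\eta M\ge1$,
\begin{equation}\label{eq:lowdeg}
\delta_\nu\le\delta_1+s\le3bm\eta Ms .
\end{equation}
Because $T$ is balanced, the span of $e_1,\dots,e_\nu$ is $W(t)$ for some \emph{nonzero} subspace $W\subseteq\cQ$. This is our only use of balancedness.

From now on we work over $K$. Let $\cZ\subseteq K^{rB}$ be the set of common zeros of $W$. For $P\in K[[\tau]]^B$, let $\jet P\in K^{rB}$ list the coefficients of $P$ modulo $\tau^r$. We will show that $\lambda\wedge\lambda'\ne0$ forces $W=0$.

\subsection{The Set $\cZ$ is Invariant Under Reparametrization}

\begin{lemma}\label{lem:invariance}
If $\jet P\in\cZ$ and $\varphi\in\tau K[[\tau]]$, then $\jet(P\circ\varphi)\in\cZ$.
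\end{lemma}
\begin{proof}
For a polynomial $\varphi$, let $\beta_{l,i}(t)$ be the coefficient of $u^l$ in $(\varphi(t+u)-\varphi(t))^i$. The chain rule reads
\[
(P\circ\varphi)^{[l]}=\sum_{i\le l}\beta_{l,i}\cdot(P^{[i]}\circ\varphi).
\]
Let $\rho_\varphi(t)$ be the substitution $Y_{l,j}\mapsto\sum_{i\le l}\beta_{l,i}(t)Y_{i,j}$. It preserves each $\deg_j$ and does not increase weights, so it acts on $\cQ[t]$ by an $a\times a$ matrix. This matrix is triangular when the monomials are ordered by weight, and its diagonal entries are powers of $\varphi'$. If $\deg\varphi\le r$, its entries have degree at most $wr$.

When $\varphi(0)=0$ we have $Q(\jet(P\circ\varphi))=(\rho_\varphi(0)Q)(\jet P)$. Since only $\varphi\bmod\tau^r$ matters, it suffices to show that
\begin{equation}\label{eq:inv}
\rho_\varphi(0)W\subseteq W\qquad\text{whenever }\deg\varphi\le r.
\end{equation}
This is trivial if $\nu=a$, so assume that $\nu<a$. Condition \eqref{eq:inv} is Zariski closed in $\varphi$. We may therefore assume that $\varphi'$ has no zero in $T$.

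Let $\cN=\operatorname{adj}(\rho_\varphi(t))\cdot W[t]$. This module has rank $\nu$, and $\vol\cN\le a^2wr$. We claim that $\cost_\theta(\cN)=\cost(W)$ for every $\theta\in T$.

Put $\psi(\tau)=\varphi(\theta+\tau)-\varphi(\theta)$. Then $\psi(0)=0$ and $\psi'(0)\ne0$, and $\rho_\psi(\tau)=\rho_\varphi(\theta+\tau)$ is invertible over $K[[\tau]]$. Define a $K$-linear bijection of $\cQ[[\tau]]$ by
\[
Q^\psi=\rho_\psi(\tau)^{-1}\cdot Q\big|_{\tau\mapsto\psi(\tau)}.
\]
By the chain rule, $Q^\psi\{P\circ\psi\}=Q\{P\}\circ\psi$. Composition with $\psi$ permutes each $\Lambda_{A,c}$ and preserves orders of vanishing. So, by \eqref{eq:semantic}, $Q^\psi\in\Gamma$ if and only if $Q\in\Gamma$. The bijection maps $W[[\tau]]$ onto $\rho_\psi(\tau)^{-1}W[[\tau]]$, which is the $K[[\tau]]$-module generated by the expansions of $\cN$ at $\theta$. This proves the claim.

Now \eqref{eq:CRT} and \eqref{eq:D}, together with $s\ge D^2$, give
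\[
\vol(\cN\cap\cE)=\vol\cN+s\cost(W)\le a^2wr+\sigma(\nu)\le\sigma(\nu)+\frac sD .
\]
The gap at $\nu$ exceeds $s/D$, so Lemma~\ref{lem:vol} shows that $\cN$ spans $W(t)$. Hence $\rho_\varphi(t)$ preserves $W(t)$, and therefore maps $W$ into $W[t]$. Setting $t=0$ gives \eqref{eq:inv}.
\end{proof}

\subsection{The Jets of the Hyperplane Lie in $\cZ$}
For each $\theta\in T$, the polynomial $h-\theta$ has $N$ distinct roots, so $h'$ does not vanish on $S$. At any $x\in K$ with $h'(x)\ne0$, the function $\tau=h(X)-h(x)$ is a local parameter. We write $f_x(\tau)$ for the expansion of $f$ in this parameter.

Let $\xi\in uK(X)[[u]]$ be the unique solution of $h(X+\xi)=h(X)+u$. For $f\in K[X]$, define $\mathsf D_if\in K(X)$ by $f(X+\xi)=\sum_i(\mathsf D_if)u^i$. We record two facts about these operators.

\begin{lemma}\label{lem:derivs}
The function $h'^{\,2i}\,\mathsf D_if$ is a polynomial of degree at most $\deg f+iN$. If $h'(x)\ne0$, then $(\mathsf D_if)_x=(f_x)^{[i]}$.
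\end{lemma}
\begin{proof}
Substituting $\xi=h'\xi_1$ and $u=h'^{\,2}u_1$ turns the equation for $\xi$ into
\[
\xi_1+\sum_{l\ge2}h^{[l]}h'^{\,l-2}\,\xi_1^l=u_1 .
\]
Here the coefficient of $\xi_1^l$ has degree at most $(l-1)N$. By induction, the coefficient of $u_1^i$ in $\xi_1$ is a polynomial of degree at most $(i-1)N$. Its counterpart in $\xi$ then has degree at most $iN$. Expanding $f(X+\xi)=\sum_lf^{[l]}\xi^l$ gives the first statement.

For the second, let $X_x(\tau)$ be the expansion of $X$ at $x$. The series $X_x(\tau+u)-X_x(\tau)$ solves the equation for $\xi$, so it is the expansion of $\xi$. Hence $f(X+\xi)$ expands to $f_x(\tau+u)$.
\end{proof}

\begin{lemma}\label{lem:vanish}
Let $P=\sum_lg_lf_l$, where the $g_l\in K[X]$ have degree less than $r$. Then $\jet P_x\in\cZ$ for every $x\in K$ with $h'(x)\ne0$.
\end{lemma}
\begin{proof}
Let $Q$ be one of $e_1,\dots,e_\nu$. Let $G\in K(X)$ be obtained from $Q$ by setting $t=h(X)$ and $Y_{i,j}=\mathsf D_iP_j$. Write $\Sigma=\sum_\alpha|c_\alpha|$, and note that $\Sigma\le bBn$.

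At $\alpha\in S$, the expansion of $G$ is $\big(Q|_{t=h(\alpha)+\tau}\big)\{P_\alpha\}$. The form $Q|_{t=h(\alpha)+\tau}$ lies in $\Gamma$, and $P_\alpha\in\Lambda_{A_\alpha,c_\alpha}$. By \eqref{eq:semantic}, $G$ vanishes at $\alpha$ to order at least $M|c_\alpha|$. So $G$ has at least $M\Sigma$ zeros, counted with multiplicity.

Every monomial of $\cQ$ has weight at most $w$ and satisfies $\deg_j\le(1+2\eta)M$. By Lemma~\ref{lem:derivs} and \eqref{eq:lowdeg}, $h'^{\,2w}G$ is a polynomial of degree at most
\begin{align*}
\delta_\nu N+(1+2\eta)M\sum_j(k_j+r)+2wN
&\le M\Sigma-\gamma Mn+(3bm+2bB)\eta Mn+(2MBr+2w)N\\
&\le M\Sigma-\tfrac12\gamma Mn+(2MBr+2w)N\\
&<M\Sigma .
\end{align*}
The last step uses $n=sN\ge D^2N$ and \eqref{eq:D}. Thus $G=0$.

Each element of $W$ is a $K(t)$-combination of $e_1,\dots,e_\nu$. So it, too, vanishes under the substitution $Y_{i,j}=\mathsf D_iP_j$. Evaluating this identity at $x$ proves the lemma.
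\end{proof}

\subsection{Completing the Proof}

\begin{proof}[Proof of Proposition~\ref{prop:hyperplane}]
Suppose that $\lambda\wedge\lambda'\ne0$. All but finitely many $x\in K$ satisfy the following three conditions:
\begin{itemize}
\item $h'(x)\ne0$;
\item $f_1(x),\dots,f_{B-1}(x)$ are linearly independent;
\item $\lambda(x)$ and $\lambda'(x)$ are linearly independent.
\end{itemize}
Fix such an $x$. Every $P\in K[[\tau]]^B$ with $\langle\lambda_x,P\rangle=0$ is a $K[[\tau]]$-combination of the expansions $(f_l)_x$. Modulo $\tau^r$, its coefficients agree with expansions of polynomials in $X$ of degree less than $r$. So Lemma~\ref{lem:vanish} gives
\begin{equation}\label{eq:hyperplane}
\langle\lambda_x,P\rangle=0\quad\Longrightarrow\quad\jet P\in\cZ .
\end{equation}

Now take any $P\in K[[\tau]]^B$ such that
\begin{equation}\label{eq:open}
\langle\lambda(x),P(0)\rangle=0,\qquad\langle\lambda'(x),P(0)\rangle\ne0,\qquad\langle\lambda(x),P'(0)\rangle\ne0 .
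\end{equation}
The bivariate series $\langle\lambda_x(\tau),P(u)\rangle$ vanishes at the origin, and both of its partial derivatives are nonzero there. By the formal implicit function theorem, there is $\psi\in\tau K[[\tau]]$ with $\psi'(0)\ne0$ and $\langle\lambda_x,P\circ\psi\rangle=0$. By \eqref{eq:hyperplane}, $\jet(P\circ\psi)\in\cZ$. Applying Lemma~\ref{lem:invariance} to the compositional inverse of $\psi$, we get $\jet P\in\cZ$.

The jets that satisfy \eqref{eq:open} form a nonempty Zariski open subset of the hyperplane $\sum_j\lambda_j(x)Y_{0,j}=0$. Hence this linear form divides every element of $W$. Since $\lambda\wedge\lambda'\ne0$, the vector $\lambda(x)$ takes infinitely many pairwise non-proportional values as $x$ varies. A nonzero polynomial cannot have infinitely many non-proportional linear factors. Therefore $W=0$, a contradiction.
\end{proof}

\appendix
\section{Mutual Correlated Agreement}\label{app:mca}

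We prove the third item of Corollary~\ref{cor:apps}. The idea of deriving correlated agreement from LCL profiles is due to \cite{GG25}, and the pruning step is from \cite{KRSW23}.

Let $b=\lfloor4/\eps\rfloor+1$, and suppose that $S$ is $(b-2,2^b,\eps/2)$-faithful. Call $z$ \emph{exceptional} if it violates the conclusion. For each exceptional $z$, fix a violating set $A_z$ and a codeword $c_z$ that agrees with $u+zv$ on $A_z$.

We first show that the vectors $(1,z,c_z)$ span a space of dimension less than $b$. Otherwise, choose $z_1,\dots,z_b$ for which these vectors are independent. Let $W\subseteq\F_q^b$ be spanned by $(1,\dots,1)$ and $(z_1,\dots,z_b)$. Put $I_\alpha=\{l\mid\alpha\in A_{z_l}\}$, and let $V_\alpha$ consist of the vectors that agree on $I_\alpha$ with an element of $W$. Then $W\subseteq V_\alpha$ and $\codim V_\alpha\ge|I_\alpha|-2$.

The matrix with columns $c_{z_1},\dots,c_{z_b}$ has its $\alpha$-th row in $V_\alpha$. By independence, its rows span $U=\F_q^b/W$ after reduction modulo $W$. So the code contains $(\overline\cV,U)$, where $\overline V_\alpha=V_\alpha/W$. This profile has at most $2^b$ types, and
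\[
R_{\overline\cV,U}\ge\frac{\sum_\alpha(|I_\alpha|-2)}{(b-2)n}\ge\frac{b(R+\eps)-2}{b-2}\ge R+\frac\eps2 .
\]
This contradicts faithfulness. Hence all the $c_z$ lie in a subcode $\cC_0$ of dimension less than $b$.

Every nonzero codeword has at least $\eps n$ nonzero coordinates in $A_z$. Choosing coordinates one at a time, we find at least $(\eps n)^b$ tuples in $A_z^b$ on which the restriction of $\cC_0$ is injective. By averaging, a single tuple has this property for at least an $\eps^b$ fraction of the exceptional $z$.

For those $z$, the codeword $c_z$ is a fixed linear function of the values of $u+zv$ on that tuple. Thus $c_z=c_0+zc_1$ for fixed codewords $c_0$ and $c_1$. Since $z$ is exceptional, some $\alpha\in A_z$ has $(u_\alpha,v_\alpha)\ne(c_{0,\alpha},c_{1,\alpha})$. The equation $u_\alpha+zv_\alpha=c_{0,\alpha}+zc_{1,\alpha}$ then determines $z$ from $\alpha$. So there are at most $n$ such values $z$, and at most $n\eps^{-b}$ exceptional values in all. \qed

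\end{document}
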